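# Non-integrability near the triangular points of the restricted planar circular 3-body problem below the Gascheau–Routh mass ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all but countably many mass ratios below the Gascheau–Routh value, the restricted planar circular 3-body problem has no additional analytic or meromorphic first integral in any neighborhood of the Lagrangian point $L_4$. For these mass ratios every Birkhoff normalization at $L_4$ diverges, and isolated periodic orbits accumulate at the equilibrium. This answers, outside a countable set of parameters, a question that goes back to Siegel. The key fact is that the resonant coefficient of the normal form is non-zero at an explicit dense set of resonances. We prove it by perturbation theory in the 5-adic absolute value, with no numerical computation.

## 1. Introduction

### 1.1. Integrability near an elliptic equilibrium

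This paper concerns the equilibria $L_4$ and $L_5$ of the restricted planar circular 3-body problem (RPC3BP). They undergo a Hamiltonian Hopf bifurcation when the mass ratio $\mu$ crosses the Gascheau–Routh value $\mu_1$. We study the whole range $0<\mu<\mu_1$, in which they are elliptic.

Near a non-resonant elliptic equilibrium, a formal symplectic transformation takes an analytic Hamiltonian to its Birkhoff normal form, which is integrable. Siegel [Si41, Si54] showed that this transformation diverges for generic Hamiltonians. His argument perturbs infinitely many Taylor coefficients, so it does not apply to a prescribed system. The question for the Lagrangian points of the RPC3BP goes back to [Si41] and, as far as we know, has remained open. Our main result reads as follows.

**Theorem 1.1.** *There is a countable set $\mathcal E\subset(0,\mu_1)$ such that the following holds for every $\mu\in(0,\mu_1)\setminus\mathcal E$.*

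1. *The energy level of $L_4$ contains a sequence of isolated periodic orbits converging to $L_4$. More precisely, for every large integer $a$ there is one with period of order $5^a$, at distance of order $5^{-a/2}$ from $L_4$.*
2. *Every first integral that is meromorphic in some neighborhood of $L_4$ is functionally dependent on the Hamiltonian.*
3. *Every formal symplectic transformation that takes the Hamiltonian to Birkhoff normal form at $L_4$ diverges.*

The theorem is deduced in Section 2.2. A periodic orbit is called isolated if it is an isolated fixed point of its Poincaré map in the energy level. A meromorphic function is a quotient of real analytic functions. By symmetry, the same statements hold at $L_5$.

The restriction $\mu<\mu_1$ is needed. Beyond $\mu_1$ the point $L_4$ is a complex saddle, and a second local analytic integral exists by Moser's theorem [Mo58].

We do not know whether $\mathcal E$ can be reduced to the resonant mass ratios, and the proof does not decide whether a given non-resonant $\mu$ belongs to it. We also do not prove that the separatrices of the periodic orbits split.

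### 1.2. The restricted planar circular 3-body problem

Place primaries of masses $1-\mu$ and $\mu$ at $(-\mu,0)$ and $(1-\mu,0)$ in a frame rotating with unit angular velocity. The motion of the massless body is governed by

$$
H=\frac{|p|^2}{2}-(q_1p_2-q_2p_1)-\frac{1-\mu}{|q+(\mu,0)|}-\frac{\mu}{|q-(1-\mu,0)|}.
$$

The equilibrium $L_4$ lies at $q=(\frac12-\mu,\frac{\sqrt3}2)$. For $0<\mu<\mu_1=\frac12(1-\frac19\sqrt{69})$ its eigenvalues are $\pm i\omega_1,\pm i\omega_2$, where

$$
\omega_1>\omega_2>0,\qquad \omega_1^2+\omega_2^2=1,\qquad \omega_1^2\omega_2^2=\tfrac{27}{4}\mu(1-\mu). \tag{1.1}
$$

The ratio $\tau=\omega_2/\omega_1$ is an analytic diffeomorphism from $(0,\mu_1)$ onto $(0,1)$. For coprime $m<n$, let $\mu_{m,n}$ be the mass ratio with $\tau=m/n$. At this value the normal form has a resonant term of degree $m+n$, with a coefficient $A_{m,n}$ defined in (2.2). Call the pair $(m,n)$ *admissible* if

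$$
n=5^a,\qquad 1<m<n,\qquad m\equiv1\pmod 5 .
$$

The corresponding mass ratios are dense in $(0,\mu_1)$.

**Theorem 1.2.** *$A_{m,n}\neq0$ for every admissible pair $(m,n)$.*

The same analysis has two consequences for generic masses.

**Corollary 1.3.** *For a residual set of $\mu\in(0,\mu_1)$, the Birkhoff normal form at $L_4$ is itself a divergent series.*

**Corollary 1.4.** *Consider the planar 3-body problem with positive masses $M_0+M_1+M_2=1$, reduced by translations and rotations. For a residual set of masses in the region of linear stability $27(M_0M_1+M_1M_2+M_2M_0)<1$, it is not analytically Liouville integrable in any neighborhood of Lagrange's equilateral relative equilibrium.*

### 1.3. Earlier results

Poincaré [Po92] excluded first integrals of the RPC3BP that are also analytic in $\mu$. For fixed $\mu$, non-integrability is known near infinity, through transverse homoclinic orbits [Xi92, GMS16], and in complex neighborhoods of the primaries [Ya24]. For small $\mu$ there is chaotic motion associated with $L_3$ [BGG23]. None of these results excludes an integral defined only near $L_4$.

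Baldomá, Martín and Scarcella [BMS25] study the other side of the Hopf bifurcation. They obtain transverse homoclinic orbits to $L_4$ for $\mu$ slightly above $\mu_1$, provided that a Stokes constant is not zero. Their work is the starting point of this one, although we neither use nor verify that hypothesis. On both sides of $\mu_1$, the difficulty is to show for one concrete Hamiltonian that an obstruction beyond every fixed order does not vanish.

In the elliptic range, the twist was computed in [DD67] (see also [MS86]), and the coefficients of the $1:2$ and $1:3$ resonances in [Ma69]. Resonant periodic orbits near $L_4$ were constructed by Meyer and Palmore [MP70] with the method of Birkhoff and Lewis [BL34]. That method cannot tell isolated orbits from tori filled with periodic orbits.

For generic or specially constructed systems much more is known. See [Ze73] for homoclinic points, and [PM03, Go12, Kr22, Fa23] for divergence of the normalization and of the normal form. For polynomial area-preserving maps, Moser [Mo60] derived non-integrability from the finiteness of the set of points of each period. No such finiteness is available for the RPC3BP.

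### 1.4. Resonances of high order and 5-adic perturbation theory

Whether $A_{m,n}$ vanishes is an algebraic question, so it can be studied with any absolute value on $\overline{\mathbb Q}$. If $n=5^a$, then $\omega_1=n/\sqrt{m^2+n^2}$ is 5-adically small. By (1.1), so is one of the two masses. Hence, 5-adically, the system is a small perturbation of the Kepler problem with two time scales, whatever the real value of $\mu$. We show that the obstruction is then dominated by a first order term of Melnikov type, which can be computed modulo 5.

We learned the use of valuations to exclude degeneracies from Gleason's argument in complex dynamics (see [Ep12]). The computation modulo 5 is a $p$-curvature computation in the sense of [Ka72]. To pass from the resonant mass ratios to the others we use analyticity in the parameter, in the spirit of [Xi92, AMS23].

### 1.5. Structure of the paper

Section 2 states the technical form of the result, Theorem 2.1, together with two dynamical propositions, and derives from them all the statements above. Section 3 proves Theorem 2.1 from three intermediate results, which are established in Sections 4, 5 and 6. Section 7 proves the dynamical propositions.

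## 2. Resonances, periodic orbits and first integrals

### 2.1. Normal forms and the main technical result

We subtract a constant so that $H(L_4)=0$, and write $O_k$ for terms of degree at least $k$. Locally in $\mu$ there are linear complex coordinates $w_1,w_2$, analytic in $\mu$, such that

$$
\dot w_j=i\,\partial H/\partial\bar w_j,\qquad H=\omega_1I_1-\omega_2I_2+O_3,\qquad I_j=|w_j|^2 .
$$

We use two normal forms. Each is obtained from these coordinates by an analytic symplectic change that is tangent to the identity and analytic in $\mu$.

First, if $\tau\ne\frac12,\frac13$, then

$$
H=\omega_1I_1-\omega_2I_2+B_2(I_1,I_2)+O_5, \tag{2.1}
$$

with $B_2$ a quadratic form. By [DD67, MS86], $B_2(\omega_2,\omega_1)$ vanishes exactly when $36-541\omega_1^2\omega_2^2+644\omega_1^4\omega_2^4=0$. This happens for a single $\mu\in(0,\mu_1)$. We call $\mu$ *regular* if it is none of these three exceptional values.

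Second, for $\mu$ close to $\mu_{m,n}$,

$$
H=B(I_1,I_2)+A(\mu)\,w_1^mw_2^n+\overline{A(\mu)}\,\bar w_1^m\bar w_2^n+O_{m+n+1}, \tag{2.2}
$$

with $B=\omega_1I_1-\omega_2I_2+\dots$ a polynomial. We put $A_{m,n}=A(\mu_{m,n})$.

The technical result says that the formal invariant surface tangent to two of the eigendirections is obstructed at the resonance. We write $X_H$ for the Hamiltonian vector field.

**Theorem 2.1.** *Let $(m,n)$ be admissible, $\mu=\mu_{m,n}$, $\alpha=-i\omega_2$ and $\beta=i\omega_1$. There is no complex formal power series $Z(x,y)$ with $Z(0,0)=L_4$, $\partial_xZ(0,0)\neq0$ and $\partial_yZ(0,0)\ne0$ such that*

$$
(\alpha x\partial_x+\beta y\partial_y)Z=X_H(Z)\quad \text{modulo the ideal }(x^{n+1},y^m). \tag{2.3}
$$

**Remark 2.2.** Complex conjugation changes $(\alpha,\beta)$ into $(-\alpha,-\beta)$. The map $(q,p)\mapsto(-q_1,q_2,p_1,-p_2)$ reverses time and changes $\mu$ into $1-\mu$. The map $(q,p)\mapsto(q_1,-q_2,-p_1,p_2)$ reverses time and exchanges $L_4$ and $L_5$. So the solvability of (2.3) is unaffected by any of these three changes.

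*Proof of Theorem 1.2.* Suppose that $A_{m,n}=0$, and treat $w$ and $\bar w$ in (2.2) as independent variables. Then $(w_1,w_2,\bar w_1,\bar w_2)=(y,x,0,0)$ satisfies (2.3) up to terms $O_{m+n}$. All such terms lie in $(x^{n+1},y^m)$, which contradicts Theorem 2.1. ∎

### 2.2. Isolated periodic orbits and first integrals

Let $\mu$ be regular. In the coordinates of (2.1), set

$$
w_1=\rho\sqrt\kappa\,e^{is},\qquad w_2=\rho\,e^{-i\theta}.
$$

Then $H=\rho^2h$, where $h=\omega_1\kappa-\omega_2+\rho^2B_2(\kappa,1)+O(\rho^3)$ is analytic up to and across $\rho=0$. Solve $h=0$ for $\kappa$ and put $I=I_2=\rho^2$. The punctured energy level of $L_4$ is then given by

$$
I_1=K(I,\theta,s)=\tau I+\tfrac12bI^2+\rho^5K_1(\rho,\theta,s),\qquad b=-2B_2(\tau,1)/\omega_1\ne0,
$$

with $K_1$ analytic. With $s$ as time, the flow on this level is

$$
\theta'=\partial_IK,\qquad I'=-\partial_\theta K. \tag{2.4}
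$$

Let $P$ be its time $2\pi$ map, starting at $s=0$.

Let $J$ be a compact interval of regular values near which (2.1) is analytic in $\mu$. If $\mu_{m,n}\in\operatorname{int}J$, define

$$
I_*=\frac{m/n-\tau}{b},\qquad J_{m,n}=\{\mu\in\operatorname{int}J:\ 0<\operatorname{sgn}(b)(m-n\tau)<6\}.
$$

The set $J_{m,n}$ is an open interval with $\mu_{m,n}$ as an endpoint.

**Proposition 2.3.** *There is $n_0=n_0(J)$ with the following property. If $n\ge n_0$ and $A_{m,n}\ne0$, then for all $\mu\in J_{m,n}$ outside a discrete subset, $P^n$ has an isolated fixed point with $I_*/2<I<2I_*$.*

**Proposition 2.4.** *Let $\mu$ be regular, with $\tau$ irrational. If there is a first integral that is meromorphic near $L_4$ and functionally independent of $H$, then no periodic orbit of $\{H=0\}$ close enough to $L_4$ is isolated.*

Both propositions are proved in Section 7.

*Proof of Theorem 1.1.* Cover the regular values by the interiors of countably many intervals $J$. Let $\mathcal E$ consist of the non-regular values, the values with $\tau$ rational, and the discrete sets of Proposition 2.3 for all these $J$ and all admissible pairs. This set is countable.

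Take $\mu\in\operatorname{int}J\setminus\mathcal E$ and $n=5^a$. Choose $m\equiv1\pmod5$ with

$$
1\le\operatorname{sgn}(b)(m-n\tau)<6 .
$$

For large $a$, the pair $(m,n)$ is admissible, $\mu_{m,n}\in\operatorname{int}J$, $\mu\in J_{m,n}$, and $I_*$ is of order $1/n$. Theorem 1.2 and Proposition 2.3 give item 1. Proposition 2.4 then gives item 2. A convergent normalization would make $I_1$ an analytic integral independent of $H$, so item 3 follows. ∎

### 2.3. Generic masses

*Proof of Corollary 1.3.* Let $(m,n)$ be admissible and $N=m+n$. Near $\mu_{m,n}$ we can normalize up to degree $2N-2$, analytically in $\mu$. What remains is a polynomial in the actions, plus $w_1^mw_2^n$ times a polynomial in the actions, plus the conjugate of the latter.

When $\tau$ is irrational, the resonant terms can be removed as well. In degrees up to $2N-2$, the only new term depending on the actions alone comes from the bracket of the two monomials of degree $N$. It equals

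$$
\pm\frac{|A(\mu)|^2}{m\omega_1-n\omega_2}\left(m^2I_1^{m-1}I_2^n+n^2I_1^mI_2^{n-1}\right).
$$

By Theorem 1.2, a coefficient of the Birkhoff normal form therefore tends to infinity as $\mu\to\mu_{m,n}$. So, for each integer $C$, the set of $\mu$ for which all coefficients of each degree $d$ are bounded by $C^d$ is nowhere dense. Baire's theorem concludes the proof. ∎

*Proof of Corollary 1.4.* Use Jacobi vectors, fix the angular momentum, and keep the vector from $M_0$ to $M_1$ horizontal. The reduced vector field $X$, written in positions and velocities, is analytic in the masses up to and including $M_2=0$. At $M_2=0$ the radial motion of the binary decouples, and over its circular orbit $X$ is the RPC3BP.

Put $\sigma=M_0M_1+M_1M_2+M_2M_0$. With unit angular velocity, the eigenvalues at Lagrange's equilibrium are $\pm i,\pm i\omega_1,\pm i\omega_2$, where (1.1) holds with $\sigma$ in place of $\mu(1-\mu)$ [SM71]. Consider the equation $(\alpha x\partial_x+\beta y\partial_y)Z=X(Z)$, with $\alpha=-i\omega_2$, $\beta=i\omega_1$, and linear terms chosen analytically in the masses.

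Let $(m,n)$ be admissible. Each component of $\{\tau=m/n\}$ in the simplex of masses is a circular arc. At an endpoint of the arc one mass vanishes, and we label it $M_2$. The integer $m^2+n^2$ is not a square, since $(c-m)(c+m)=5^{2a}$ and $5\nmid m$ would force $m=(n^2-1)/2>n$. Hence, on the arc, $j\alpha+k\beta\neq\pm i$ for all integers $j,k$.

It follows that the only nonlinear monomial $x^jy^k$ with $j\le n$ and $k<m$ that is resonant on the arc is $x^ny^{m-1}$, for which $j\alpha+k\beta=-\beta$. The other coefficients in this range are analytic near the arc. The component of this one along the eigenvector of $-\beta$ has the form $o/(n\alpha+m\beta)$, with $o$ analytic.

At $M_2=0$ the components of $Z$ describing the binary are constant. Theorem 2.1 and Remark 2.2 then give $o\ne0$ at the endpoint, and thus on a dense subset of the arc. The union of these arcs is dense. As in the previous proof, $Z$ diverges for a residual set of masses, which we may take to be non-resonant.

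By Ito's theorem [It89], analytic Liouville integrability at a non-resonant equilibrium implies the existence of a convergent Birkhoff normalization. In the normalized coordinates $Z$ is linear, so it would converge. ∎

## 3. Proof of the main technical result

We assume that (2.3) has a solution $Z$ and derive a contradiction. The argument has four steps.

- We write $H$ in Poincaré variables and pass to a 5-adic field (Sections 3.1 and 3.2).
- We describe the curve $Z(0,y)$, which is slow in the 5-adic sense (Section 3.3).
- We show that the coefficients of $x^j$, $0<j<n$, are close to those of the Kepler problem (Section 3.4).
- We check that the solvability condition for the coefficient of $x^n$ fails modulo 5 (Section 3.5).

### 3.1. Poincaré variables

Put $Q=q+(\mu,0)$ and $\widetilde P=p+(0,\mu)$. Up to a constant,

$$
H=\tfrac12|\widetilde P|^2-\frac1{|Q|}-(Q_1\widetilde P_2-Q_2\widetilde P_1)+\mu U,\qquad U=\frac1{|Q|}+Q_1-\frac1{|Q-(1,0)|}-\frac12 .
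$$

Consider the osculating orbit of the Kepler Hamiltonian $\frac12|\widetilde P|^2-1/|Q|$. Let $L^2$ be its semimajor axis, $G$ its angular momentum, $\lambda$ the mean longitude and $\varpi$ the longitude of the pericenter. Set

$$
\varphi=\lambda-\tfrac\pi3,\qquad \Lambda=L-1,\qquad \xi=\sqrt{L-G}\,e^{-i\varpi},\qquad \eta=\sqrt{L-G}\,e^{i\varpi}.
$$

These are analytic coordinates centered at $L_4$, for every $\mu\in(0,1)$. In them,

$$
H=\mathcal K(\Lambda)+\xi\eta+\mu U,\qquad \mathcal K(\Lambda)=\frac12-\Lambda-\frac1{2(1+\Lambda)^2}=-\frac32\Lambda^2+O_3,
$$

and the equations of motion are

$$
\dot\varphi=\mathcal K'(\Lambda)+\mu U_\Lambda,\qquad \dot\Lambda=-\mu U_\varphi,\qquad \dot\xi=i(\xi+\mu U_\eta),\qquad \dot\eta=-i(\eta+\mu U_\xi). \tag{3.1}
$$

The function $U$ does not depend on $\mu$. It vanishes at $L_4$ together with its gradient, and its Taylor coefficients are algebraic.

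We also use the variable $t=u-1$, where $u$ is defined near $u=1$ by

$$
\sin\frac\lambda2=\frac1{1+u^2},\qquad\text{so that}\qquad \frac{d\lambda}{dt}=-\frac{4}{(1+u^2)\sqrt{2+u^2}}. \tag{3.2}
$$

### 3.2. The 5-adic setting

Equation (2.3) is a finite system of polynomial equations over $\overline{\mathbb Q}$ for the coefficients of $Z$. By the Nullstellensatz, we may assume that these coefficients are algebraic.

Embed $\overline{\mathbb Q}$ in the complete algebraically closed field $\mathbb C_5$. Until the end of Section 6, $|\cdot|$ is the absolute value of $\mathbb C_5$, normalized by $|5|=1/5$. We write $\mathcal O=\{|c|\le1\}$, and $\equiv$ denotes congruence modulo the maximal ideal of $\mathcal O$.

Let $\epsilon=|n|=5^{-a}$. We have

$$
\beta^2=-\frac{n^2}{m^2+n^2},\qquad (\alpha-i)(\alpha+i)=-\beta^2,\qquad \tfrac{27}4\mu(1-\mu)=\alpha^2\beta^2 .
$$

By Remark 2.2 we may change the sign of $(\alpha,\beta)$ and replace $\mu$ by $1-\mu$. We can therefore arrange that

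$$
n\alpha+m\beta=0,\qquad|\beta|=\epsilon,\qquad |\alpha-i|=|\mu|=\epsilon^2 . \tag{3.3}
$$

Then $\nu=\mu/\beta^2$ satisfies $|\frac{27}4\nu+1|\le\epsilon^2$.

For a series $f=\sum f_kv^k/k!$ in one or several variables, we call $f_k$ its *Hurwitz coefficients* and put $\|f\|=\sup|f_k|$. For $\mathcal R=\mathcal O$ or $\mathcal R=\mathcal O[[t]]$, let $\mathcal R\langle v\rangle$ be the set of series whose Hurwitz coefficients lie in $\mathcal R$.

By the formulas of Leibniz and Faà di Bruno, the Hurwitz coefficients of a product or a composition are polynomials with integer coefficients in those of the series involved. This has the following consequences.

- The set $\mathcal R\langle v\rangle$ is a ring. It is stable under differentiation and under substitution of series without constant term.
- An implicit equation whose linear part is a unit can be solved in $\mathcal R\langle v\rangle$.
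- We have $\|fg\|\le\|f\|\|g\|$. If $f,g,\tilde g$ have norm at most $1$ and $g(0)=\tilde g(0)=0$, then $\|f(g)-f(\tilde g)\|\le\|g-\tilde g\|$.

Let $U_0(t)$ and $U_n(t)$ be the restrictions of $U$ and $\partial_\xi^nU$ to $\Lambda=\xi=\eta=0$. The following lemma is proved in Section 4.

**Lemma 3.1.**

1. *$U$ and its derivatives with respect to $\varphi,\Lambda,\xi,\eta$ belong to $\mathcal O[[t]]\langle\Lambda,\xi,\eta\rangle$ and to $\mathcal O\langle\varphi,\Lambda,\xi,\eta\rangle$.*
2. *$U_0=-\frac12(2+u^2)\left(\frac{u^2-1}{u^2+1}\right)^2$.*
3. *$U_n'(0)$ is a unit of $\mathcal O$.*

### 3.3. The slow curve

Write $\vartheta=y\partial_y$. The next result is proved in Section 5.

**Proposition 3.2.** *The equation $\beta\vartheta Z_0=X_H(Z_0)$ has a formal solution $Z_0(y)=(\varphi_0,\Lambda_0,\xi_0,\eta_0)$ with $Z_0(0)=0$, $Z_0'(0)\ne0$ and*

$$
\|\varphi_0\|\le1,\qquad\|\Lambda_0\|\le\epsilon,\qquad\|\xi_0\|,\|\eta_0\|\le\epsilon^2 .
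$$

*Let $t_0(y)$ be the value of $t$ along $Z_0$. For every $f\in\mathcal O[[t]]$, the $m$-th Hurwitz coefficient of $f(t_0(y))$ is congruent to $3^{(m-1)/5}f'(0)$.*

The eigenvalue $\beta$ is simple, and $k\beta$ is not an eigenvalue for $k\ge2$, because $\omega_1>\omega_2$. So the equation for $Z_0$ determines its solution order by order, up to a scaling of $y$. After such a scaling, $Z(0,y)=Z_0(y)+O(y^m)$.

### 3.4. The fast harmonics

Let $Z_{jk}=(\varphi_{jk},\Lambda_{jk},\xi_{jk},\eta_{jk})$ be the Hurwitz coefficients of $Z$. The following bounds are proved in Section 6.

**Proposition 3.3.** *After a scaling of $x$, we have $\xi_{10}=1$, and all the other components of the $Z_{jk}$ with $0<j<n$ and $0\le k<m$ satisfy*

$$
|\varphi_{jk}|\le\tfrac1{25},\qquad|\Lambda_{jk}|\le\tfrac\epsilon5,\qquad|\xi_{jk}|,\,|\eta_{jk}|\le\tfrac15 .
$$

### 3.5. The solvability condition

Define

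$$
Z^<=Z_0(y)+\sum_{0<j<n}\ \sum_{k<m}Z_{jk}\frac{x^jy^k}{j!\,k!},\qquad W=\sum_{k<m}Z_{nk}\frac{y^k}{k!},
$$

and write $f^{[n]}=\partial_x^nf|_{x=0}$. The coefficient of $x^n$ in (2.3) gives

$$
(n\alpha+\beta\vartheta)W=DX_H(Z_0)W+X_H(Z^<)^{[n]}+O(y^m).
$$

The vector $T=\vartheta Z_0$ is $O(y)$ and satisfies $\beta\vartheta T=DX_H(Z_0)T$. Let $\Omega$ be the symplectic form, normalized by $\Omega(\cdot,X_H)=dH$. It has constant coefficients, and $DX_H$ is infinitesimally symplectic. Hence

$$
(n\alpha+\beta\vartheta)\,\Omega(T,W)=S+O(y^{m+1}),\qquad S=T\cdot\nabla H(Z^<)^{[n]} .
$$

Since $n\alpha+m\beta=0$, **the coefficient of $y^m$ in $S$ is zero.**

We now estimate $S$. The series $Z^<$ contains no term in $x^n$, so

$$
\begin{aligned}
S={}&\mu\,\vartheta\varphi_0\;U_\varphi(Z^<)^{[n]}+\vartheta\Lambda_0\,\big(\mathcal K'(\Lambda^<)+3\Lambda^<+\mu U_\Lambda(Z^<)\big)^{[n]}\\
&+\mu\,\vartheta\xi_0\;U_\xi(Z^<)^{[n]}+\mu\,\vartheta\eta_0\;U_\eta(Z^<)^{[n]} .
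\end{aligned}
$$

By Propositions 3.2 and 3.3,

$$
\|\Lambda^<\|\le\epsilon,\qquad \|Z^<-(\varphi_0,0,x,0)\|\le\tfrac15 .
$$

The series $\mathcal K'(\Lambda)+3\Lambda$ has integer coefficients and starts in degree two. Together with Lemma 3.1(1), this shows that the last three terms of $S$ have norm at most $\epsilon^3$.

In the first term we may replace $Z^<$ by $(\varphi_0,0,x,0)$, with an error of norm at most $|\mu|/5$. That term then becomes $\mu\,\vartheta[U_n(t_0(y))]$. Since $|\mu|=\epsilon^2$, we obtain

$$
\big\|S/\mu-\vartheta[U_n(t_0(y))]\big\|\le\tfrac15 .
$$

By Proposition 3.2, the $m$-th Hurwitz coefficient of $S/\mu$ is congruent to

$$
m\,3^{(m-1)/5}\,U_n'(0).
$$

By Lemma 3.1(3), this is a unit. This contradiction proves Theorem 2.1. ∎

## 4. The perturbing function

In this section we prove Lemma 3.1. Let $z=Q_1+iQ_2$ and $z^*=Q_1-iQ_2$. Then

$$
U=\mathcal U(z,z^*)=(zz^*)^{-1/2}+\tfrac12(z+z^*-1)-\big((z-1)(z^*-1)\big)^{-1/2}.
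$$

Let $E$ be the eccentric longitude and put $\varsigma=\sqrt{2L-\xi\eta}/L$. The eccentricity $e$ satisfies $e\,e^{-i\varpi}=\varsigma\xi$, and the formulas of elliptic motion read

$$
\begin{aligned}
\lambda&=E-\frac{\varsigma}{2i}\left(\xi e^{iE}-\eta e^{-iE}\right),\\
z&=L^2\left[\Big(1-\frac{\xi\eta}{2L}\Big)e^{iE}+\frac{\eta^2}{2L}e^{-iE}-\varsigma\eta\right].
\end{aligned} \tag{4.1}
$$

The formula for $z^*$ is obtained by exchanging $\xi$ and $\eta$ and changing the sign of $E$.

### 4.1. Integrality

The numbers $2$ and $3$ are units of $\mathcal O$. Hence $d\lambda/dt$ and

$$
\zeta=e^{i\lambda}=\left(\frac{u\sqrt{2+u^2}+i}{1+u^2}\right)^2
$$

are units of $\mathcal O[[t]]$.

The first line of (4.1) is an implicit equation for $E-\lambda$ with linear part $1$. So $E-\lambda$, and with it $z$ and $z^*$, lie in $\mathcal O[[t]]\langle\Lambda,\xi,\eta\rangle$. The two radicands in $\mathcal U$ equal $1$ at $L_4$, and the binomial series of $(1+v)^{-1/2}$ has coefficients in $\mathcal O$. Thus $U$ lies in the same ring. This ring is stable under $\partial_\varphi=(d\lambda/dt)^{-1}\partial_t$ and under the other three derivatives.

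Moreover, $\varphi(t)\in\mathcal O\langle t\rangle$ and $\varphi'(0)$ is a unit, so $t(\varphi)\in\mathcal O\langle\varphi\rangle$. This proves item 1.

For $\Lambda=\xi=\eta=0$ we have $z=\zeta$. With $\mathsf s=\sin(\lambda/2)$,

$$
U_0=\frac32-2\mathsf s^2-\frac1{2\mathsf s}=-\frac{(\mathsf s+1)(2\mathsf s-1)^2}{2\mathsf s}.
$$

Substituting $\mathsf s=1/(1+u^2)$ gives item 2.

### 4.2. The coefficient of $\xi^n$

Set $\Lambda=\eta=0$, $X=\xi\zeta/\sqrt2$ and $Y=\xi e^{iE}/\sqrt2$. Then (4.1) becomes

$$
Y=Xe^Y,\qquad z=\zeta e^Y,\qquad z^*=\zeta^{-1}e^{-Y}(1-Y)^2 .
$$

By Lagrange's inversion formula, the $n$-th Hurwitz coefficients in $X$ of $Y$, $e^Y$ and $e^{-Y}$ are

$$
n^{n-1}\equiv0,\qquad(n+1)^{n-1}\equiv1,\qquad-(n-1)^{n-1}\equiv-1 .
$$

Since $n$ is a power of $5$, the binomial coefficients $\binom nj$ with $0<j<n$ are divisible by $5$. Therefore $\partial_X^n$ is a derivation of $\mathcal O[[t]]\langle X\rangle$ modulo $5$. At $X=0$ this gives $\partial_X^nz\equiv\zeta$ and $\partial_X^nz^*\equiv-\zeta^{-1}$.

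The function $\mathcal U$ is built from ring operations and inverse square roots of units, so any derivation acts on it by the chain rule. Consequently

$$
U_n\equiv\Big(\frac{\zeta}{\sqrt2}\Big)^n\big(\zeta\,\mathcal U_z-\zeta^{-1}\mathcal U_{z^*}\big)(\zeta,\zeta^{-1})=-i\Big(\frac{\zeta}{\sqrt2}\Big)^n\frac{dU_0}{d\lambda}.
$$

By item 2, $U_0=-\frac32t^2+O(t^3)$. So the right-hand side is $t$ times a unit of $\mathcal O[[t]]$, which proves item 3. ∎

## 5. The slow curve

In this section we prove Proposition 3.2.

### 5.1. The fixed point equation

We look for an invariant curve that is a graph over $t$:

$$
\Lambda=\beta g_1(t),\qquad\xi=\beta^2g_2(t),\qquad\eta=\beta^2g_3(t),\qquad g\in\mathcal B=(t\,\mathcal O[[t]])^3 .
$$

We give $\mathcal B$ the supremum norm of the ordinary Taylor coefficients, for which it is complete. For $k\geq1$ we have $|\beta^k/k!|\le\epsilon$. By Lemma 3.1(1), the values of $U$ and its derivatives on the graph therefore lie in $\mathcal O[[t]]$, and they are $\epsilon$-Lipschitz functions of $g$.

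On the graph, the first equation of (3.1) reads $\dot t=\beta V$, where

$$
V=\frac{\beta^{-1}\mathcal K'(\beta g_1)+\beta\nu U_\Lambda}{d\lambda/dt}\in t\,\mathcal O[[t]],\qquad V\equiv-\frac{3g_1}{d\lambda/dt}.
$$

Since $U=O_2$, the energy on the graph satisfies

$$
\beta^{-2}H=-\tfrac32g_1^2+\nu U_0+\beta R,\qquad R\in t^2\mathcal O[[t]].
$$

Both $V$ and $R$ are $1$-Lipschitz functions of $g$.

By Lemma 3.1(2), $U_0=-\frac{81}8g_*^2$, where

$$
g_*=\frac29\sqrt{2+u^2}\;\frac{u^2-1}{u^2+1}
$$

is $t$ times a unit. The condition $H=0$ and the last two equations of (3.1) thus hold if

$$
g_1=g_*\Big(-\frac{27}4\nu+\frac{2\beta R}{3g_*^2}\Big)^{1/2},\qquad g_2=-\nu U_\eta-i\beta Vg_2',\qquad g_3=-\nu U_\xi+i\beta Vg_3' .
$$

The radicand is within $\epsilon$ of $1$, and the root is given by the binomial series. The right-hand sides define an $\epsilon$-Lipschitz map from $\mathcal B$ to itself, so there is a fixed point.

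At the fixed point $g_1\equiv g_*$, and (3.2) gives

$$
V\equiv\tfrac16(u^2-1)(u^2+2). \tag{5.1}
$$

The equation for $\dot\Lambda$ follows from the other three, because $H$ vanishes on the curve and $H_\Lambda=\beta V\,d\lambda/dt$ is not the zero series. So the curve is invariant.

It follows that $\beta V'(0)$ is one of the eigenvalues $\pm\alpha,\pm\beta$. Since $V'(0)\equiv1$ by (5.1), we conclude that $V'(0)=1$.

### 5.2. The parametrization and its coefficients modulo 5

Put

$$
c=\frac1t-\frac1V\in\mathcal O[[t]],\qquad\Phi=\exp\int_0^tc,
$$

and let $t_0(y)$ be the inverse of $y=t/\Phi(t)$. Then $\vartheta t_0=V(t_0)$. Substituting $t_0$ in the graph gives a solution $Z_0$ of $\beta\vartheta Z_0=X_H(Z_0)$.

By Lagrange's formula, for $k\ge1$ the $k$-th Hurwitz coefficient of $f(t_0(y))$ is

$$
f_k=\partial_t^{k-1}(\Phi^kf')\big|_{t=0}=(\partial_t+kc)^{k-1}f'\big|_{t=0}.
$$

It lies in $\mathcal O$ whenever $f'\in\mathcal O[[t]]$. Taking $f=\varphi,g_1,g_2,g_3$ gives the bounds in Proposition 3.2.

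Now take $k=m$ and reduce modulo the maximal ideal. Since $m\equiv1$, the operator becomes $(\partial_t+c)^{m-1}$. In characteristic $5$ we have $\partial_t^5=0$ on power series. Jacobson's formula (see [Ka72, §7]) then gives

$$
(\partial_t+c)^5=c^5+c^{(4)},
$$

where the right-hand side acts by multiplication. Hence

$$
f_m\equiv\big(c(0)^5+c^{(4)}(0)\big)^{(m-1)/5}f'(0).
$$

By (5.1),

$$
c\equiv\frac1{u+1}+\frac2{u^2+2}=\frac1{2+t}+\frac2{3+2t+t^2}.
$$

The constant term of this series is $\frac76\equiv2$. Its coefficient of $t^4$ is $\frac1{32}-\frac{22}{243}\equiv-1$. Therefore $c(0)^5+c^{(4)}(0)\equiv32-24\equiv3$, as claimed. ∎

## 6. The fast harmonics

In this section we prove Proposition 3.3. Throughout, $0<j<n$, $0\le k<m$ and $d=j\alpha+k\beta$.

### 6.1. The divisors

Every integer $l$ with $0<l<n$ satisfies $|l|\ge5\epsilon$. We claim that

$$
|d|\ge5\epsilon,\qquad|d+i|\ge5\epsilon^2,\qquad|d-i|\ge5\epsilon^2\ \text{ if }(j,k)\ne(1,0). \tag{6.1}
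$$

By (3.3), $|k\beta|\le\epsilon<|j\alpha|$, which gives the first bound.

For the other two, note that $d\pm i$ differs from $(j\pm1)\alpha+k\beta$ by a number of absolute value $\epsilon^2$. If $0<j\pm1<n$, then $|(j\pm1)\alpha+k\beta|\ge5\epsilon$, as before. If $j-1=0$, this quantity is $k\beta$, with $0<k<n$. If $j+1=n$, it is $(k-m)\beta$, with $0<m-k<n$. In the last two cases its absolute value is at least $5\epsilon^2$. This proves (6.1).

### 6.2. The induction

Scale $x$ so that the largest component of $Z_{10}$ has absolute value $1$. We argue by induction on $j+k$.

Consider the coefficients $Z_{j'k'}$ with $j'\le j$, $k'\le k$ and $(j',k')\neq(j,k)$. By Proposition 3.2 and the induction hypothesis, they lie in $\mathcal O^4$ and satisfy $|\Lambda_{j'k'}|\le\epsilon$. Let $M$ be the maximum of $1$ and the absolute values of the components of $Z_{jk}$.

The $(j,k)$ Hurwitz coefficient of any first derivative of $U$, evaluated at $Z$, is an affine function of $Z_{jk}$ with coefficients in $\mathcal O$. So its absolute value is at most $M$. The $(j,k)$ Hurwitz coefficient of $\mathcal K'(\Lambda)+3\Lambda$ has absolute value at most $\epsilon^2$. Equations (2.3) and (3.1) therefore give

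$$
|d\,\Lambda_{jk}|,\quad|d\,\varphi_{jk}+3\Lambda_{jk}|,\quad|(d-i)\xi_{jk}|,\quad|(d+i)\eta_{jk}|\ \le\ \epsilon^2M .
$$

By (6.1),

$$
|\Lambda_{jk}|\le\frac{\epsilon M}5,\qquad|\varphi_{jk}|\le\frac M{25},\qquad|\eta_{jk}|\le\frac M5,
$$

and also $|\xi_{jk}|\le M/5$ if $(j,k)\ne(1,0)$.

For $(j,k)=(1,0)$ we have $M=1$ by the choice of scaling. The bounds then force $|\xi_{10}|=1$, and a further scaling of $x$ by a unit makes $\xi_{10}=1$. In all other cases, every component of $Z_{jk}$ has absolute value at most $M/5$. This forces $M=1$ and completes the induction. ∎

## 7. The dynamics on the energy level of $L_4$

We return to the usual absolute value and to the notation of Section 2.2.

### 7.1. Proof of Proposition 2.3

*The Birkhoff–Lewis curve.* In this step, constants depend only on $J$. For $\mu\in J_{m,n}$ we have $nI_*=O(1)$. The remainder $\rho^5K_1$ satisfies

$$
\partial_I^j\partial_\theta^k(\rho^5K_1)=O(I^{5/2-j}).
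$$

Consider the solution of (2.4) with initial condition $(\theta_0,I_0)$, where $I_*/2\le I_0\le2I_*$. If $n$ is large, then for $0\le s\le2\pi n$ we have

$$
I(s)-I_0=O(nI_*^{5/2})=O(I_*^{3/2}).
$$

Consequently

$$
\theta(2\pi n)-\theta_0-2\pi m=2\pi n\left(b(I_0-I_*)+O(I_*^{3/2})\right). \tag{7.1}
$$

The derivatives $v_1=\partial I/\partial I_0$ and $v_2=\partial\theta/\partial I_0$ start at $(1,0)$ and satisfy

$$
v_1'=O(I_*^{3/2})v_1+O(I_*^{5/2})v_2,\qquad v_2'=\big(b+O(I_*^{1/2})\big)v_1+O(I_*^{3/2})v_2 .
$$

As long as $|v_1|\le2$, the second equation gives $v_2=O(n)$. The first then gives $v_1=1+O(I_*^{1/2})$. So these bounds hold on the whole interval, and

$$
v_2(2\pi n)=2\pi n\big(b+O(I_*^{1/2})\big)\neq0 .
$$

Hence, for $n\ge n_0$, the expression (7.1) has a unique zero $I_0=\Gamma(\theta_0,\mu)$ in $(I_*/2,2I_*)$. The function $\Gamma$ is analytic on $\mathbb T\times J_{m,n}$.

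For the solution starting at $(\theta_0,\Gamma(\theta_0,\mu))$, define

$$
\mathcal M(\theta_0,\mu)=I(2\pi n)-\Gamma(\theta_0,\mu).
$$

The exact symplectic map $P^n$ sends the graph of $\Gamma$ to the graph of $\Gamma+\mathcal M$. So $\mathcal M(\cdot,\mu)$ has mean zero, and it vanishes somewhere.

Each zero gives a fixed point of $P^n$, and all nearby fixed points lie on the graph of $\Gamma$. By analyticity, these fixed points are isolated unless $\mathcal M(\cdot,\mu)$ vanishes identically. The values of $\mu$ for which this happens form a discrete subset of $J_{m,n}$, unless $\mathcal M$ vanishes on all of $\mathbb T\times J_{m,n}$. It remains to exclude this last possibility.

*The limit $\mu\to\mu_{m,n}$.* Suppose that $\mathcal M$ vanishes identically. Fix $(m,n)$ and let $\mu\to\mu_{m,n}$ in $J_{m,n}$, so that $I_*\to0$. For every $\theta_0$ we have a periodic orbit of bounded period, along which $I_1$ and $I_2$ are of order $I_*$.

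Pass to the coordinates of (2.2), which differ from those of (2.1) by $O_2$. The phase $\chi=\arg(Aw_1^mw_2^n)$ has initial value $\arg A-n\theta_0+o(1)$, and

$$
\dot\chi=m\omega_1-n\omega_2+o(1)=o(1).
$$

So we can choose $\theta_0$ such that $\chi=\pi/2+o(1)$ during a whole period. Since $A_{m,n}\neq0$, along this orbit

$$
\dot I_2=2n|A|\,I_1^{m/2}I_2^{n/2}\sin\chi+O\big(I_*^{(m+n+1)/2}\big)>0 .
$$

This is impossible on a periodic orbit. ∎

### 7.2. Proof of Proposition 2.4

Use $(\rho,h,\theta,s)$ as coordinates near the torus $\mathbb T_0=\{\rho=h=0\}$. The vector field extends analytically across $\rho=0$ and leaves $\Sigma=\{h=0\}$ and $\{\rho=0\}$ invariant. On $\mathbb T_0$ it is the linear flow $\dot s=\omega_1$, $\dot\theta=\omega_2$, which is minimal because $\tau$ is irrational. A first integral $F$ as in the statement lifts to a meromorphic function near $\mathbb T_0$.

We first follow an argument of Poincaré. Multiply $F$ by a power of $H=\rho^2h$ so that its restriction to $\Sigma$ is defined and not zero. If this restriction is constant, subtract the constant and repeat. Were the process infinite, then near a generic point of $\Sigma$ the function $F$ would be a formal Laurent series in $H$ with constant coefficients. This would give $dF\wedge dH=0$. So we obtain a non-constant meromorphic first integral $\widetilde F$ on $\Sigma$.

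There is an integer $k$ such that, near a generic point of $\mathbb T_0$, the function $\widetilde F$ is $\rho^k$ times a non-vanishing analytic function. The set of points of $\mathbb T_0$ with this property is open, non-empty and invariant under the flow. By minimality, it is all of $\mathbb T_0$.

If $k=0$, then $\widetilde F$ is constant on $\mathbb T_0$. Subtracting this constant and applying the same argument, we may assume that $k\neq0$. Then $\partial_\rho\widetilde F\ne0$ for all small $\rho>0$.

On the section $s=0$, therefore, $\widetilde F$ is a first integral of the area-preserving map $P$ without critical points near $\rho=0$. Its Hamiltonian flow commutes with $P$. This flow moves every periodic point with small $\rho>0$ along a curve of periodic points of the same period, so none of them is isolated. ∎
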